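\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bR}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\pO}{\partial\Omega}
\newcommand{\cO}{\overline\Omega}
\newcommand{\ds}{\,{\rm d}s}
\newcommand{\dt}{\,{\rm d}t}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Global curve shortening flow with finitely many singularities\\ for open and closed curves in non-convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study curve shortening flow for embedded open and closed curves in a bounded domain $\Omega\subset\bR^2$, with a right angle condition at the endpoints. If $\Omega$ is not convex, a curve can run into $\pO$ and then has to be cut. We prove that the flow continues uniquely through all such events and has only finitely many singular times in $[0,\infty)$. It either vanishes or converges to finitely many orthogonal chords. This holds if $\pO$ is real analytic, and also for generic smooth boundaries, with no genericity assumption on the initial curve. It fails for some smooth boundaries. As an application we describe almost every level set of the level set flow with Neumann boundary conditions.
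\end{abstract}

\section{Introduction}

Let $\Omega\subset\bR^2$ be a bounded domain with smooth boundary and outer unit normal $\nu$. We are interested in embedded curves in $\cO$ that move according to
\begin{subequations}\label{eq:pde}
\begin{alignat}{2}
x_t&=x_{ss} &\qquad&\text{in } I\times(0,T),\label{eq:csf}\\
x\in\pO,\quad x_s&=\pm\nu(x) &&\text{on }\partial I\times(0,T).\label{eq:bc}
\end{alignat}
\end{subequations}
Here $s$ is arclength, $I=\bR/\mathbb Z$ for a closed curve and $I=(0,1)$ for an arc. Rubinstein, Sternberg and Keller \cite{RSK} derived \eqref{eq:pde} from the Allen--Cahn equation, and described fronts that shrink to a point or tend to a chord of $\Omega$. Error bounds for finite element approximations were proved by Deckelnick and Elliott \cite{DE} and, for a scheme of second order in time, by Deckelnick and N\"urnberg \cite{DN}. Both papers compute long-time evolutions in a disk with a hole, while their error analysis assumes a smooth solution. This raises the question of how often smoothness is lost in such a domain, and what happens afterwards.

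For closed curves in the plane the answer is given by the theorems of Gage--Hamilton \cite{GH} and Grayson \cite{Gr}. For arcs in a convex domain, Langford and Zhu \cite{LZ} showed that the flow is smooth until it shrinks to a round half-point or converges to a chord. See \cite{BS} for another proof, and \cite{NV} for higher codimension under an entropy bound. In a non-convex domain a curve can become tangent to $\pO$, and in order to remain in $\cO$ it has to break there. Global weak solutions exist as level set flows \cite{GS,KKR} and as Brakke flows \cite{Ed}. If the curvature has one sign, their singular set has parabolic dimension at most one \cite[Theorem~1.1]{EHIZ}. The well-posedness theory of Bao and Haslhofer \cite{BH1,BH2} allows general domains, but it requires all singularities to be cylindrical or half-cylindrical, which a tangency is not.

In this paper we show that \eqref{eq:pde} has a unique global solution which is cut at every tangency, that it has finitely many singular times, and that it converges. For immersed closed curves, finiteness follows from the loss of total curvature or of self-intersections at each singularity \cite{AG,An}. Neither argument applies here. A cut creates two new right angles, and intersections with $\pO$ obey no Sturmian principle because $\pO$ is not a solution. In fact, finiteness is false for some smooth domains. Analyticity of the curve does not settle the matter either, since its radius of analyticity degenerates at the endpoints, and these may converge to the point of tangency.

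Our proof rests on the observation that endpoints approach a tangency at time $T$ much faster than diffusion acts. At time $t$ they are still at distance $c(T-t)^{1/3}\gg(T-t)^{1/2}$. This yields a full Taylor expansion at the singular point, even if infinitely many cuts precede it. We then show that the order of contact is finite, and that a contact of finite order is isolated in space and time. Several of our tools are adapted from earlier work: the two-point method of Huisken \cite{Hu98} with the reflected arclengths of \cite{LZ}, weights that keep extrema away from the boundary as in \cite{EHIZ}, the monotonicity formula \cite{Hu90,Bu,Ed}, and the expanding hole lemma \cite{Wh,EHIZ}.

Section~\ref{sec:form} defines the flow with cuts and states the main result, which is proved in Section~\ref{sec:proof}. Section~\ref{sec:ls} contains the application to level sets. The Appendix shows how to restart the flow from an arc that is tangent to $\pO$.

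\subsection*{Notation}
The tangent angle of a curve is $\theta$, its curvature is $\kappa=\theta_s$ and its length is $L$. On an arc, $\sigma$ is the arclength distance to the nearer endpoint. Curves \emph{converge} if they have uniformly convergent parameterisations. We fix $h\in C^\infty(\cO)$ that is positive in $\Omega$ and equals $\dist(\cdot,\pO)$ near $\pO$.

At $p\in\pO$ we use Cartesian coordinates $(\xi,y)$ with origin $p$, in which $\Omega$ is locally $\{y>b(\xi)\}$, where $b=b_p$ satisfies $b(0)=b'(0)=0$. We put $Q=\cO\cap[-\delta,\delta]^2$, with $\delta$ so small that $|\nabla h-(0,1)|\le\frac1{10}$ in $Q$. If a curve is a graph $y=v(\xi,t)$ in $Q$, then $u=v-b$ is comparable to $h$. The letters $c,C$ denote positive constants that may change from line to line.

\section{The flow with cuts}\label{sec:form}

A \emph{classical flow} is a smooth solution of \eqref{eq:pde} consisting of embedded curves that lie in $\Omega$ except for their endpoints. With $\cH=\partial_t-\partial_s^2$ we have, for smooth functions $\psi(x,t)$,
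\begin{equation}\label{eq:H}
\partial_t\ds=-\kappa^2\ds,\qquad \cH\theta=0,\qquad \cH\psi=\psi_t-D^2\psi(x_s,x_s).
\end{equation}
We use three known facts. First, a smooth arc that meets $\pO$ orthogonally has a unique evolution for a short time \cite{St}. Second, if a solution is a graph with bounded gradient in a backward parabolic cylinder, then all its derivatives are bounded in a smaller one. This extends up to smooth initial data, and up to $\pO$ for graphs over the normal direction \cite{Li,St}. Third, solutions are analytic in space and of Gevrey class two in time \cite{Fr,KN}: if $v_t=v_{\xi\xi}/(1+v_\xi^2)$ and $|v_\xi|\le1$ in $(-\varrho,\varrho)\times(-\varrho^2,0]$, then, with an absolute constant $C$,
\begin{equation}\label{eq:gev0}
|\partial_\xi^j\partial_t^lv(0,0)|\le C^{j+2l}(j+2l)!\,\varrho^{1-j-2l},\qquad j+l\ge1.
\end{equation}

We fix $C_\Omega$ and $f\in C^\infty(\cO)$ such that
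\begin{equation}\label{eq:f}
\nu(x)\cdot(z-x)\le C_\Omega|z-x|^2,\qquad \partial_\nu f(x)\ge C_\Omega+1\qquad\forall\,x\in\pO,\ z\in\cO .
\end{equation}

\begin{lemma}\label{lem:dist}
For a classical flow and $t_1<t_2$, every point of $\Gamma(t_2)$ lies within distance $C\sqrt{t_2-t_1}$ of $\Gamma(t_1)$.
\end{lemma}
\begin{proof}
Let $z\in\cO$ and $\psi=e^{2f(x)}|x-z|^2$. By \eqref{eq:f}, $\partial_\nu\psi>0$ on $\pO\setminus\{z\}$, so a positive minimum of $\psi$ on $\Gamma(t)$ is not attained at an endpoint. Since $\cH\psi\ge-C$, the function $\min_{\Gamma(t)}\psi+Ct$ is nondecreasing. Now take $z\in\Gamma(t_2)$.
\end{proof}

The next lemma says that a gap in a curve of height $w$ opens with speed of order $1/w$. It also holds with the direction of $\xi$ reversed.

\begin{lemma}\label{lem:hole}
Let $w>0$ be small, $a\ge0$, $t_2-t_1\ge16wa$ and $J=[\xi_0-2w,\xi_0+a+2w]\subset(-\delta,\delta)$. Suppose that a classical flow satisfies $h<w$ on $\Gamma(t)\cap Q\cap\{\xi\in J\}$ for $t\in[t_1,t_2]$. If $\Gamma(t_1)\cap Q$ has no point with $|\xi-\xi_0|\le w$, then $\Gamma(t_2)\cap Q$ has no point with $\xi_0\le\xi\le\xi_0+a$.
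\end{lemma}
\begin{proof}
Let $G=(h+w)^2/(4w)$, $V=a/(t_2-t_1)$ and
\[
F_-=\xi_0-\xi-G,\qquad F_+=\xi-\xi_0-V(t-t_1)-G,\qquad F=\max(F_-,F_+).
\]
On $\Gamma(t)\cap Q\cap\{\xi\in J\}$ we have $F>0$ for $t=t_1$, and $F\ge w$ where $\xi\in\partial J$. A minimum of $F$ with value in $(0,w)$ is a local minimum of $F_-$ or $F_+$, because $F_-+F_+<0$. It is not at an endpoint, where the inward derivative is at most $\frac1{10}-\frac12$. Hence $|\xi_s|\le|h_s|$ at the minimum, so $h_s^2\ge\frac14$ and
\[
\partial_tF_\pm\ge\cH F_\pm\ge\frac{h_s^2}{2w}-V-C\ge\frac1{16w}-C>0 .
\]
Thus $\min(\min F,w)$ is nondecreasing, and $F>0$ at time $t_2$.
\end{proof}

A smooth regular arc $\gamma:[0,1]\to\cO$ is \emph{admissible} if $\gamma^{-1}(\pO)=\{0,1\}$, if $h\circ\gamma$ vanishes to finite order at $0$ and $1$, and if $\gamma$ is embedded or traces a smooth embedded closed curve once. An end of order $m\ge2$ is called \emph{tangential}. The following lemma is proved in the Appendix.

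\begin{lemma}\label{lem:restart}
For every admissible arc $\Gamma$ there is a classical flow $\Gamma(t)$, $0<t\le t_1$, that converges to $\Gamma$ as $t\searrow0$. Any two such flows agree for small $t$. Moreover:
\begin{enumerate}
\item[(a)] The lengths converge, and away from the ends the flow is smooth up to $t=0$.
\item[(b)] There is $\ell_0>0$ such that the ends of any subarc of $\Gamma(t)$ of length $\ell\le\ell_0$ have distance at least $\ell/2$.
\item[(c)] If a tangential end of $\Gamma$ lies in $Q\cap\{\xi\ge0\}$, then the corresponding part of $\Gamma(t)\cap Q$ lies in $\{\xi>0\}$.
\end{enumerate}
\end{lemma}

To \emph{cut} a curve $\Gamma\subset\cO$ means to replace it by the closures of the components of $\Gamma\cap\Omega$. A curve that consists of a single point is discarded.

\begin{definition}\label{def:flow}
A family $\cG(t)$, $t>0$, is a \emph{flow with cuts} starting from $\cG_0$ if there are times $0=T_0<T_1<\dots$, finite in number or tending to infinity, with the following properties. Between consecutive times, and after the last one, $\cG(t)$ is a finite disjoint union of classical flows. Each of these converges as $t\nearrow T_i$. As $t\searrow T_i$ the components converge, one to one, to the curves obtained by cutting these limits, or to the components of $\cG_0$ if $i=0$. A time is \emph{singular} if $\cG$ is not a union of classical flows near it.
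\end{definition}

We assume that each component of $\pO$ is real analytic, or else satisfies
\begin{equation}\label{eq:generic}
\sup_{j\ge1}\Bigl(\frac{|b_p^{(j)}(0)|}{(j!)^2}\Bigr)^{1/j}=\infty\qquad\text{at each of its points }p .
\end{equation}
Our main result reads as follows.

\begin{theorem}\label{thm:main}
Let $\Omega$ be as above, and let $\cG_0$ be a finite disjoint union of embedded admissible arcs and smooth embedded closed curves in $\Omega$.
\begin{enumerate}
\item[(i)] There is a unique flow with cuts starting from $\cG_0$.
\item[(ii)] It has only finitely many singular times in $(0,\infty)$. At each of them, every component shrinks to a point, or is a closed curve that arrives at a component of $\pO$, or converges to a smooth embedded curve that meets $\pO$ at finitely many points and to finite order.
\item[(iii)] For large $t$ the set $\cG(t)$ is empty or consists of finitely many arcs. As $t\to\infty$, each of these converges smoothly to a straight segment in $\cO$ that is orthogonal to $\pO$ at both ends.
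\end{enumerate}
\end{theorem}

\begin{remark}
Condition \eqref{eq:generic} holds for a residual set of smooth embedded closed curves. Indeed, the curves that have a point with $|b_p^{(j)}(0)|\le M^j(j!)^2$ for all $j$ form a closed set in the $C^\infty$--topology. To see that it has no interior, fix $n\ge3$ and displace a curve in normal direction by $\lambda^{-n}\cos\lambda s$, with $\lambda\in\frac{2\pi}L\mathbb N$ large. This perturbation is small in $C^{n-1}$. Up to signs, order and errors $O(\lambda^{-1})$, the numbers $\lambda^{-1}b_p^{(n+1)}(0)$ and $\lambda^{-2}b_p^{(n+2)}(0)$ are then $\sin\lambda s$ and $\cos\lambda s$. So at every point one of the two derivatives is large.

Some assumption beyond smoothness is necessary. Let $D\subset\overline{B_1(0)}$ be a smooth closed topological disk such that $\partial B_1(0)\setminus D$ has infinitely many components, and let $\Omega=B_3(0)\setminus D$. Then the circle of radius $2$ is cut into infinitely many arcs at time $\frac32$.
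\end{remark}

\begin{remark}
Along a classical flow of arcs, let $\rho$ solve $\cH\rho=0$ with boundary values $0,1$ and with $\rho_s>0$ initially. Using $\rho$ as parameter gives a solution of $|x_\rho|^2x_t=x_{\rho\rho}$ with $|x_\rho|>0$, and closed curves are treated in the same way. So the regularity hypothesis of the error estimate in \cite{DN} holds for each component on every compact time interval that avoids finitely many times. We do not analyse a numerical scheme across those times.
\end{remark}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We follow a single arc through its cuts. A \emph{branch} is a family of arcs $\Gamma(t)$, $0\le t<T$, that is a classical flow outside a set $\Sigma\subset(0,T)$ without accumulation points in $[0,T)$. At each $t\in\Sigma$ we require the following. From the left, the arcs and their lengths converge to a smooth embedded arc $\Gamma(t-)$ and its length, and the convergence is smooth away from the ends. The arc $\Gamma(t)$ is an admissible subarc of $\Gamma(t-)$ with at least one tangential end, and it is continued by Lemma~\ref{lem:restart}.

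Away from the endpoints a branch is a smooth solution of \eqref{eq:csf}, also at the times in $\Sigma$. Every interior point can be traced back to $t=0$ along its normal trajectory, and its arclength distances to both ends do not decrease as we go back. Lemmas~\ref{lem:dist} and \ref{lem:hole} remain valid for branches, as do other applications of the maximum principle to functions of $x$ and $t$, since a minimum over $\Gamma(t)$ cannot jump down at a time in $\Sigma$.

Until the end of Lemma~\ref{lem:limit} we consider a branch with $T<\infty$. Constants may depend on the branch.

\begin{lemma}\label{lem:ca}
There is $\Lambda\ge1$ such that the distance $d$ and the arclength $\ell$ between any two points of $\Gamma(t)$ satisfy $\ell\le\Lambda d$ for all $t<T$.
\end{lemma}
\begin{proof}
For points $x_1,x_2$ with arclength coordinates $s_1<s_2$ let
\[
\ell_1=\ell=s_2-s_1,\quad \ell_2=s_1+s_2,\quad \ell_3=2L-\ell_2,\quad \ell_4=2L-\ell_1,\qquad S=\sum_{k=1}^4\frac1{\ell_k},
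\]
and $Z=\log d+\log S+f(x_1)+f(x_2)$. Each $\ell_k$ is the sum of $\ell$ and nonnegative multiples of $s_1$ and $L-s_2$. In particular $1\le\ell S\le4$. It suffices to show that $\min(\inf Z,-K_0)+Ct$ is nondecreasing for some large $K_0$.

Let $t\notin\Sigma$ and $\inf Z<-K_0$. The infimum is attained at a pair for which $\epsilon=d/\ell\le Ce^{-K_0}$. If $s_1=0$, then $\partial_{s_1}S=0$, and \eqref{eq:f} gives $\partial_{s_1}Z\le-1$. This is impossible, and so is $s_2=L$. With $e=(x_2-x_1)/d$, the first order conditions give $|x_s(s_i)\cdot e|\le C\epsilon$ for $i=1,2$. Hence we can choose the sign in $D=\partial_{s_2}\pm\partial_{s_1}$ such that $|e^\perp\cdot D(x_2-x_1)|\le C\epsilon^2$. Since $(\partial_t-D^2)(x_2-x_1)=0$, we obtain
\[
(\partial_t-D^2)\log d\ge-\frac{|e^\perp\cdot D(x_2-x_1)|^2}{d^2}\ge-\frac{C\epsilon^2}{\ell^2}.
\]
An arc with $\int|\kappa|\ds\le3$ has $d\ge\ell\cos\frac32$. So for small $\epsilon$ we have $\partial_t\ell_k\le-\int_{s_1}^{s_2}\kappa^2\ds\le-9/\ell$. As $|D\ell_k|\le2$ and $D^2\ell_k=0$, it follows that
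\[
(\partial_t-D^2)\log S\ge\frac1S\sum_{k=1}^4\Bigl(\frac9{\ell\,\ell_k^2}-\frac8{\ell_k^3}\Bigr)\ge\frac1{4\ell^2}.
\]
The terms with $f$ contribute at least $-C$. Since $D^2Z\ge0$, we conclude that $\partial_tZ\ge-C$ if $K_0$ is large.

At a time in $\Sigma$, passing to a subarc can only increase $S$. Just after such a time, pairs with $\ell\le\ell_0$ have $Z\ge-K_0$ by Lemma~\ref{lem:restart}(b), and on the other pairs $Z$ converges uniformly by Lemma~\ref{lem:restart}(a). So there is no downward jump.
\end{proof}

\begin{remark}\label{rem:avoid}
The same computation applies to two points on disjoint flows, with $S=1$ and $\epsilon=d$. Hence two disjoint flows, together with everything cut from them, keep a positive distance on bounded time intervals; compare \cite{BH2}.
\end{remark}

\begin{lemma}\label{lem:shr}
Let $\Gamma_n$ be curves with $\ell\le\Lambda d$ and $\int_{\Gamma_n}(\kappa+\frac12x\cdot x_s^\perp)^2e^{-|x|^2/4}\ds\to0$. Suppose that
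\begin{enumerate}
\item[(a)] the $\Gamma_n$ are complete and noncompact without endpoints, or
\item[(b)] the $\Gamma_n$ are orthogonal arcs in domains that converge smoothly to a half plane $H$ with $0\in\partial H$.
\end{enumerate}
Then a subsequence converges in $C^1_{\rm loc}$ with multiplicity one, and its Gaussian lengths converge. If the limit is not empty, then it is a line through $0$ in case (a). In case (b) it is the normal half line at $0$, the semicircle of radius $\sqrt2$ about $0$, or $\partial H$.
\end{lemma}
\begin{proof}
The length in any ball of radius $R$ is at most $2\Lambda R$, which controls the Gaussian tails. Suppose that the curves meet a fixed ball, and parameterise them by arclength from there. Then bounded sets correspond to bounded parameter intervals, on which we have $H^2$--bounds. So a subsequence converges to an embedded curve with $\ell\le\Lambda d$ and $\kappa=-\frac12x\cdot x_s^\perp$. It is not a point, since a short orthogonal arc has almost opposite tangents at its ends, which contradicts the $H^2$--bound.

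On the limit, $\kappa e^{-|x|^2/4}$ is constant. If it vanishes, we obtain the lines and the half line listed above. Otherwise $|\kappa|\le\frac12|x|$ shows that the curve is bounded, and so it is a compact arc with orthogonal ends on $\partial H$. It does not touch $\partial H$ elsewhere, as $\kappa$ would vanish there. Its reflection is a closed embedded self-shrinker, hence the circle \cite{AL}.
\end{proof}

\begin{lemma}\label{lem:curv}
For $t\in[\frac T2,T)$ and $j\ge0$ we have $|\partial_s^j\kappa|\le C_j\sigma^{-j-1}$.
\end{lemma}
\begin{proof}
Tracing back compact subarcs, it suffices to prove $|\kappa|\min(\sigma,\sqrt t)\le C(\Lambda)$ for smooth solutions of \eqref{eq:csf} on a compact rectangle that satisfy $\ell\le\Lambda d$, without any boundary condition. The higher derivatives then follow from interior estimates.

Otherwise there are solutions for which the maximum of this quantity tends to infinity. Rescale so that the maximum is attained at the origin at time $0$, with $|\kappa|=1$. Since $\sigma$ does not decrease backwards in time, a subsequence converges to a complete ancient solution with $|\kappa|\le2$, $\ell\le\Lambda d$ and $|\kappa|=1$ at the origin at time $0$. Huisken's Gaussian integral \cite{Hu90} centred at this point is monotone, bounded and at least $1$. By Lemma~\ref{lem:shr}(a) its limit as $t\to-\infty$ is at most $1$. So the solution is self-similar and smooth at its centre. It is therefore a line, a contradiction.
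\end{proof}

We record three consequences. First, $\Gamma(t)$ converges as $t\nearrow T$ to a point or to an embedded arc, which we denote by $\Gamma(T-)$. If $L(t)\to0$, this follows from Lemma~\ref{lem:dist}. Otherwise, let $t<t'$ and trace back a point of $\Gamma(t')$ with $\sigma\ge\lambda$ to time $t$. It moves by at most $C(T-t)/\lambda$, and its arclength coordinate changes by at most $L(t)-L(t')$. So the arclength parameterisations converge uniformly, and smoothly away from the ends.

Second, we have $0\le h\le C\sigma$ and $|h_{ss}|\le C/\sigma$. Taylor's formula with increment $\pm c\sqrt{h\sigma}$ gives
\begin{equation}\label{eq:slope}
h_s^2\le Ch/\sigma .
\end{equation}
Third, around a point with slope at most $\frac12$ the branch is a graph with slope at most $1$ in a backward cylinder of radius $c\sigma$. At such a point \eqref{eq:gev0} gives
\begin{equation}\label{eq:gev}
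|\partial_\xi^j\partial_t^lv|\le C^{j+2l}(j+2l)!\,\sigma^{1-j-2l},\qquad j+l\ge1 .
\end{equation}
In particular, $\Gamma(T-)$ is analytic away from its ends.

For $q\in\pO$, $t_*\in(0,T]$ and $\tau=t_*-t>0$ let
\[
\Phi_{q,t_*}(t)=\int_{\Gamma(t)}\phi\ds,\qquad \phi=(4\pi\tau)^{-1/2}e^{-|x-q|^2/(4\tau)}.
\]
Since $|(x-q)\cdot\nu(x)|\le C|x-q|^2$ on $\pO$, the boundary terms in Huisken's formula satisfy $|\partial_\nu\phi|\le C\tau^{-1/2}$. Hence
\begin{equation}\label{eq:mono}
\frac{\rm d}{{\rm d}t}\bigl(\Phi_{q,t_*}+C\sqrt\tau\bigr)\le-\int_{\Gamma(t)}\Bigl(\kappa+\frac{(x-q)\cdot x_s^\perp}{2\tau}\Bigr)^2\phi\ds ,
\end{equation}
and $\Phi_{q,t_*}$ can only jump down at the times in $\Sigma$. So the limit $\Theta(q,t_*)$ of $\Phi_{q,t_*}$ as $t\nearrow t_*$ exists and is upper semicontinuous in $(q,t_*)$.

By Lemma~\ref{lem:shr}(b), along a sequence of times the curves $(\Gamma(t)-q)/\sqrt\tau$ converge to the empty set, the half line, the semicircle or $\partial H$. Accordingly, $\Theta$ equals $0$, $\frac12$, $\sqrt{\pi/(2e)}$ or $1$. We call $(q,t_*)$ a \emph{tangency} if $\Theta(q,t_*)=1$. By Lemma~\ref{lem:dist}, $\Gamma(t_*-)$ lies within $C\sqrt\tau$ of $\Gamma(t)$. Hence $\Theta(q,t_*)\neq0$ if $q\in\Gamma(t_*-)$, and
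\begin{equation}\label{eq:tan}
\Theta(q,t_*)=1\quad\text{if $\Gamma(t_*-)$ contains a $C^1$--arc that starts at $q$ tangentially to $\pO$.}
\end{equation}

In the next three lemmas $(p,T)$ is a tangency. We use the coordinates at $p$, and write $\xi_q$ for the abscissa of a point $q$.

\begin{lemma}\label{lem:fast}
There are $t_0<T$ and $\delta,w_0,K,c,C>0$ such that the following holds for all tangencies $(q,t_*)$ sufficiently close to $(p,T)$, all $t\in[t_0,t_*)$ and $\tau=t_*-t$.
\begin{enumerate}
\item[(a)] On $\Gamma(t)\cap Q$ we have $h\le C(|\xi-\xi_q|^2+\tau)$. This set contains exactly one point $z_q(t)$ with $\xi=\xi_q$.
\item[(b)] Let $e\in Q$ be an endpoint of $\Gamma(t)$ with $|\xi_e|\le\delta/2$, and let $w\le w_0$. Suppose that, for all $t'\in[t,t_*)$, we have $h<w$ at the points of $\Gamma(t')\cap Q$ whose abscissa is within $Kw$ of the interval between $\xi_e$ and $\xi_q$. Then $\tau\le16w(|\xi_e-\xi_q|+Kw)$.
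\item[(c)] The endpoints of $\Gamma(t)$ have distance at least $c\tau^{1/3}$ from $q$, and $\sigma(z_q(t))\ge c\tau^{1/3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first claim that $(\Gamma(t)-q)/\sqrt\tau\to\partial H$ in $C^1_{\rm loc}$ along any sequence of tangencies and times with $(q,t_*,t)\to(p,T,T)$. For a fixed $t'<T$ we have $\Phi_{q,t_*}(t')\to\Phi_{p,T}(t')$, and this is close to $1$ if $t'$ is close to $T$. By \eqref{eq:mono} and $\Theta(q,t_*)=1$, it follows that $\Phi_{q,t_*}\to1$ uniformly on $[t,t+\frac\tau2]$. So Lemma~\ref{lem:shr} gives convergence to $\partial H$ at suitable times in this interval. At those times $\sigma/\sqrt\tau\to\infty$ on bounded rescaled sets. Tracing back and using Lemma~\ref{lem:curv}, we find subarcs of $\Gamma(t)$ that converge to $\partial H$ after rescaling. By Lemma~\ref{lem:ca} the rest of the curve leaves every bounded set, which proves the claim.

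Thus we may assume that $\Gamma(t)\cap B_{20\sqrt\tau}(q)$ is a single graph of small slope, without endpoints, whose point above $\xi_q$ is within $\sqrt\tau$ of $q$.

(a) Let $|\cH h|\le C_h$. The function $\psi=\tau^{1/4}-\frac1{16}|x-q|^2\tau^{-3/4}$ satisfies $\cH\psi\le-\frac18\tau^{-3/4}$ and is negative at the endpoints. Suppose that $h\ge8C_h\tau_1$ on $\Gamma(t)\cap B_{4\sqrt\tau}(q)$ at a time with $\tau=\tau_1$. Then the maximum principle gives $h\ge8C_h\tau_1^{3/4}\psi$ at all later times. As $\tau\to0$ this fails at points within $\sqrt\tau$ of $q$. Therefore
\[
\inf\{h(x):x\in\Gamma(t)\cap B_{4\sqrt\tau}(q)\}\le8C_h\tau .
\]
The function $u\ge0$ solves $u_t=u_{\xi\xi}/(1+v_\xi^2)+O(1)$. So the Harnack inequality \cite{Li}, between the times $t$ and $t+\frac\tau2$, yields $h\le C\tau$ on $\Gamma(t)\cap B_{4\sqrt\tau}(q)$.

Outside this ball we compare $h$ with $\tilde\psi=M(|x-q|^2-8\tau)$, for which $\tilde\psi\ge8M\tau$ and $\cH\tilde\psi=6M$. We may assume $t_*-t_0\ge\frac12(T-t_0)$. For large $M$ we then have $h\le\tilde\psi$ at time $t_0$, on the boundary of the ball and at the endpoints. Hence $h\le C(|x-q|^2+\tau)$ on $\Gamma(t)$. Since $|x-q|\le2(|\xi-\xi_q|+h)$ in $Q$, assertion (a) follows after decreasing $\delta$ and increasing $t_0$.

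(b) Let $K=2\Lambda+4$. Points of $\Gamma(t)\cap Q$ with $\xi=\xi_e$ have arclength distance at most $2\Lambda w$ from $e$. Those with $|\xi-\xi_e|\le Kw$ have arclength distance at most $2\Lambda(K+1)w$. The subarc between these two distances stays in $Q$ and on one side of the line $\xi=\xi_e$. On the other side there is no point with $2\Lambda w<|\xi-\xi_e|\le Kw$.

So Lemma~\ref{lem:hole} applies with one of the values $\xi_0=\xi_e\pm(2\Lambda+2)w$, and with the gap opening towards $\xi_q$. If the asserted inequality failed, the gap would reach $\xi_q$ before time $t_*$, contradicting (a).

(c) Let $e$ be an endpoint with $r=|e-q|\le\tau^{1/3}$. We know that $r\ge20\sqrt\tau$. By (a), if $t_0$ is close to $T$, we can apply (b) with $w=Cr^2$. This gives $\tau\le Cr^3$. The bound on $\sigma$ follows because $|z_q(t)-q|\le\sqrt\tau$.
\end{proof}

Since $\frac13<\frac12$, the degenerate bounds \eqref{eq:gev} now improve to uniform ones.

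\begin{lemma}\label{lem:smooth}
After increasing $t_0$, the following holds for all tangencies $(q,t_*)$ sufficiently close to $(p,T)$. For $t\in[t_0,t_*)$ the subarc between $z_q(t)$ and $z_p(t)$ is a graph, and each derivative of $v$ on it is bounded independently of $t$, $q$ and $t_*$. The limits at time $t_*$ satisfy $u=u_\xi=0$ at $(\xi_q,t_*)$. Moreover,
\begin{equation}\label{eq:jets}
|\partial_\xi^jv(0,T)|\le C^j(j!)^2,\qquad j\ge1 .
\end{equation}
If $\Gamma(T-)$ is not a point, then near $p$ it is the graph of a function that is smooth up to $\xi=0$ and has the derivatives $\partial_\xi^jv(0,T)$ there.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:ca} the subarc is short. Consider a point on it with arclength distances $\ell'$ and $\ell''$ from $z_q(t)$ and $z_p(t)$. Lemma~\ref{lem:fast} gives
\[
\sigma\ge\min\bigl(\ell'+c(t_*-t)^{1/3},\,\ell''+c(T-t)^{1/3}\bigr),\qquad h\le C\min\bigl(\ell'^2+t_*-t,\,\ell''^2+T-t\bigr).
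\]
So $h/\sigma$ is small, and by \eqref{eq:slope} the subarc is a graph with slope at most $\frac12$. Fix $\xi$, and let $W=\partial_\xi^j\partial_t^lv(\xi,\cdot)$ and $t'<t_*$. Then
\begin{equation}\label{eq:taylor}
W(t')=\sum_{i=0}^n\frac{(t'-t_0)^i}{i!}W^{(i)}(t_0)+\int_{t_0}^{t'}\frac{(t'-t)^n}{n!}W^{(n+1)}(t)\dt .
\end{equation}
By \eqref{eq:gev} and $\sigma\ge c(t'-t)^{1/3}$, the integrand is bounded by
\begin{equation}\label{eq:rem}
C^{j+2l+2n+2}\,\frac{(j+2l+2n+2)!}{n!}\,(t'-t)^{(n-j-2l-1)/3}.
\end{equation}
At time $t_0$ we have $\sigma\ge c$. So the choice $n=j+2l+1$ gives the uniform bounds, and for $l=0$ it gives \eqref{eq:jets}. At $z_q(t)$, both $h$ and $h/\sigma$ tend to zero, and so do $u$ and $u_\xi$.

The last assertion is clear if $p$ is an interior point of $\Gamma(T-)$. If it is an endpoint, we apply the same argument to a subarc of small fixed length that starts at $z_p(t)$ and leads away from the nearby end. On it we have $\sigma\ge\ell''+c(T-t)^{1/3}$.
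\end{proof}

The next lemma is the central step. It is the only place where the assumption on $\pO$ is used for arcs.

\begin{lemma}\label{lem:order}
There is an $m\ge2$ with $\partial_\xi^mu(0,T)\ne0$.
\end{lemma}
\begin{proof}
Suppose that $\partial_\xi^jv(0,T)=b^{(j)}(0)$ for all $j$. By \eqref{eq:jets} this excludes \eqref{eq:generic}, so the boundary component through $p$ is analytic. We shall prove that
\begin{equation}\label{eq:noend}
\text{some neighbourhood of $p$ contains no endpoint of $\Gamma(t)$ for all $t$ close to $T$.}
\end{equation}
Then $p$ is an interior point of $\Gamma(T-)$, and analytic continuation gives $\Gamma(T-)\subset\pO$. Let $p'$ be an endpoint of $\Gamma(T-)$. By \eqref{eq:tan}, $(p',T)$ is a tangency, and by Lemma~\ref{lem:smooth} it also has infinite order. So \eqref{eq:noend} holds at $p'$, which is absurd.

To prove \eqref{eq:noend}, let $\epsilon\in(0,\frac1{20}]$ be fixed below, and let $\tau_1$ be small, depending on $\epsilon$. Put
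\[
\tau_n=2^{1-n}\tau_1,\qquad t_n=T-\tau_n,\qquad r_1=c_1\tau_1^{1/3},\qquad r_{n+1}=(1-3\tau_n^\epsilon)r_n ,
\]
so that $r_n\ge\frac12r_1$ for all $n$. We show by induction that
\begin{equation}\label{eq:ind}
\Gamma(t_n)\cap Q\cap\{|\xi|\le r_n\}\ \text{ contains no endpoint, and }h\le\sqrt{\tau_n}\text{ on it.}
\end{equation}
The induction step will also exclude endpoints from $Q\cap\{|\xi|\le r_{n+1}\}$ during $[t_n,t_{n+1}]$, and this gives \eqref{eq:noend}. For $n=1$ and small $c_1$, \eqref{eq:ind} follows from Lemma~\ref{lem:fast}(a),(c).

Assume \eqref{eq:ind}, and write $\tau=\tau_n$, $r=r_n$ and $\varrho=\tau^\epsilon r\ge c\tau^{1/3+\epsilon}$. The constants below do not depend on $n$, $\tau_1$ or $\epsilon$. At time $t_n$ we have $\sigma\ge r-|\xi|$. By \eqref{eq:slope} and Lemma~\ref{lem:fast}(a), the set $\Gamma(t_n)\cap Q\cap\{|\xi|\le r-\varrho\}$ is therefore a single graph with slope at most $\frac12$. By \eqref{eq:gev}, the functions $\partial_t^lv(\cdot,t_n)$ extend holomorphically to the union of the disks
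\[
D_\xi=\{\zeta\in\mathbb C:|\zeta-\xi|<c_2(r-|\xi|)\},\qquad|\xi|\le r-\varrho,
\]
and are bounded there by $C^l(2l)!\,\varrho^{1-2l}$ for $l\ge1$. We extrapolate the solution to time $T$ by setting
\begin{equation}\label{eq:g}
g=\sum_{l=0}^N\frac{\tau^l}{l!}\,\partial_t^lv(\cdot,t_n)-b,\qquad N=\lfloor\tau^{-1/5}\rfloor .
\end{equation}
The term with index $l\ge1$ is at most $\varrho\,(Cl\tau/\varrho^2)^l$, and $N\tau/\varrho^2\le C\tau^{1/30}$. Hence the terms with $l\ge1$ sum to $O(\tau/\varrho)$, those with $l\ge2$ sum to $O(\tau^2/\varrho^3)$, and $|g|\le1$.

Next we apply \eqref{eq:taylor} at $\xi=0$ between the times $t_n$ and $T$, with order $N$. Since $\partial_\xi^jv(0,T)=b^{(j)}(0)$, the number $-g^{(j)}(0)$ is exactly the remainder term. For $j\le N/4$ the bound \eqref{eq:rem} gives
\[
\frac{|g^{(j)}(0)|}{j!}\le(CN)^{N+2}\tau^{(N-j+2)/3}\le(CN\tau^{1/4})^{N+2}\le2^{-N}.
\]
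Using Cauchy's estimates for the other Taylor coefficients, we obtain $|g|\le e^{-cN}$ on $\frac12D_0$.

Any $\xi$ with $|\xi|\le r-\varrho$ can be reached from $0$ in at most $C\log(r/\varrho)$ steps $\xi'\to\xi''$ such that $\frac12D_{\xi''}\subset\frac34D_{\xi'}$. We apply Hadamard's three circles theorem at each step. Since $\varrho/r=\tau^\epsilon$, this gives
\[
|g|\le\exp(-cN\tau^{\epsilon\mu})\quad\text{on }\tfrac12D_\xi,
\]
where $\mu$ depends only on $c_2$. We now fix $\epsilon=\min(\frac1{20},\frac1{10\mu})$, so that $|g|\le\tau$ on these disks.

By \eqref{eq:g} we then have $|u(\cdot,t_n)|\le C\tau/\varrho$ on $\frac12D_\xi$. Cauchy's estimate gives $|v_t|\le|v_{\xi\xi}|\le C+C\tau/\varrho^3$ at $(\xi,t_n)$. Inserting this into \eqref{eq:g}, we arrive at
\[
h\le C\tau(1+\tau/\varrho^3)\le C\tau\tau_1^{-3\epsilon}\qquad\text{on }\Gamma(t_n)\cap Q\cap\{|\xi|\le r-\varrho\}.
\]
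For $t\ge t_n$ we compare $h$ in $Q\cap\{|\xi|\le r-\varrho\}$ with
\[
C\tau\tau_1^{-3\epsilon}+C_h(t-t_n)+2\exp\Bigl(\frac{t-t_n}\tau-\frac{r-\varrho}{\sqrt\tau}\Bigr)\cosh\frac\xi{\sqrt\tau}.
\]
The last term is a supersolution of $\cH$, and it exceeds $h$ where $|\xi|=r-\varrho$. Also $h=0$ at any endpoint. As $\varrho/\sqrt\tau\ge c\tau^{\epsilon-1/6}$, the maximum principle yields
\[
h<w:=C\tau\tau_1^{-3\epsilon}\qquad\text{on }\Gamma(t)\cap Q\cap\{|\xi|\le r-2\varrho\},\quad t_n\le t<T .
\]
For small $\tau_1$ we have $w\le\sqrt{\tau_{n+1}}$ and $Kw\le\varrho$. Suppose that $Q$ contains an endpoint with $|\xi|\le r-3\varrho=r_{n+1}$ at a time in $[t_n,t_{n+1}]$. Then Lemma~\ref{lem:fast}(b) gives
\[
\tfrac12\tau\le16wr\le C\tau\,\tau_1^{1/3-3\epsilon},
\]
which is false for small $\tau_1$. This completes the induction.
\end{proof}

\begin{lemma}\label{lem:finite}
The set $\Sigma$ is finite.
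\end{lemma}
\begin{proof}
Otherwise there are times $t_i\nearrow T$ in $\Sigma$ and tangential ends $q_i$ of $\Gamma(t_i)$ that converge to some $p\in\pO$. By \eqref{eq:tan} each $(q_i,t_i)$ is a tangency, and by upper semicontinuity so is $(p,T)$. Write $\xi=\xi_{q_i}$ and $\tau=T-t_i$. As $q_i$ is an endpoint of $\Gamma(t_i)$, Lemma~\ref{lem:fast}(c) gives $0<\tau\le C|\xi|^3$.

Let $a_{jl}=(-1)^l\partial_\xi^j\partial_t^lu(0,T)/(j!\,l!)$. By Lemma~\ref{lem:order} there is a smallest $m$ with $a_{m0}\ne0$. Lemma~\ref{lem:smooth} allows us to expand first in space at time $t_i$, and then in time along $\xi=0$. Since $u=u_\xi=0$ at $(\xi,t_i)$, we obtain
\begin{equation}\label{eq:two}
\sum_{j,l\le m}a_{jl}\xi^j\tau^l=O(|\xi|^{m+1}),\qquad\sum_{j,l\le m}j\,a_{jl}\xi^j\tau^l=O(|\xi|^{m+1}).
\end{equation}
Let $n\le\infty$ be the smallest index with $a_{n1}\ne0$. The function $W=u_t=v_t$ solves the homogeneous equation $W_t=(W_\xi/(1+v_\xi^2))_\xi$. Hence $a_{jl}=0$ whenever $l\ge1$ and $j+2(l-1)<n$.

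If $n\ge m$, then all terms with $l\ge1$ are $O(\tau|\xi|^m)$, and \eqref{eq:two} contradicts $a_{m0}\ne0$. If $n<m$, then all terms with $l\ge1$ other than $B=a_{n1}\xi^n\tau$ are $O(\tau|\xi|^{n+1})$. With $A=a_{m0}\xi^m\ne0$, the relations \eqref{eq:two} say that both $A+B$ and $mA+nB$ are $o(|A|+|B|)$. This is impossible, since $m\ne n$.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $\Gamma(t)$, $0\le t<T<\infty$, be a maximal classical flow of arcs that does not shrink to a point. Then $\Gamma(T-)$ is a smooth embedded arc that meets $\pO$ at finitely many points. Each of them is an orthogonal endpoint or a point of tangential contact of finite order, and at least one is of the second kind.
\end{lemma}
\begin{proof}
Let $p\in\Gamma(T-)\cap\pO$. The semicircle cannot occur at $(p,T)$, as it would force $L(t)\to0$. If $\Theta(p,T)=1$, then Lemmas~\ref{lem:smooth} and \ref{lem:order} apply.

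Let $\Theta(p,T)=\frac12$ and let $R$ be large. There are times $t_1=T-\tau_1$ arbitrarily close to $T$ at which the rescaled curve is $C^1$--close to the half line in $B_{2R}(0)$. Follow the point that has arclength distance $R\sqrt{\tau_1}$ from the endpoint at time $t_1$. As long as it stays at distance $\frac12R\sqrt{\tau_1}$ from $\pO$, Lemma~\ref{lem:curv} shows that it moves by at most $C\sqrt{\tau_1}/R$, and that its tangent turns by at most $C/R^2$. So this remains true up to time $T$.

The subarc from this point to the endpoint does not get longer, so the tangent at the endpoint turns by at most $CR\sqrt{\tau_1}$. By the maximum principle for $\theta$, the subarc remains a graph of small slope over the normal direction. It is therefore smooth up to time $T$, and $p$ is an orthogonal endpoint.

In both cases $p$ is isolated in $\Gamma(T-)\cap\pO$. If there were no tangency, the classical flow could be continued.
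\end{proof}

It remains to consider infinite time intervals.

\begin{lemma}\label{lem:infty}
For a branch with $T=\infty$ the set $\Sigma$ is finite, and $\Gamma(t)$ converges smoothly to a segment that is orthogonal to $\pO$ at both ends.
\end{lemma}
\begin{proof}
Let $E=\int\kappa^2\ds$. The length decreases to a limit $L_\infty$, and $\int_t^\infty E\le L(t)-L_\infty$. A short orthogonal arc has $E\ge1/L$, so $L_\infty>0$. Differentiating \eqref{eq:bc} gives $|\kappa_s|\le C|\kappa|$ at the ends. Together with $\max\kappa^2\le E/L+2\sqrt E\,\|\kappa_s\|_{L^2}$ this yields, outside $\Sigma$,
\[
E'\le-2\|\kappa_s\|_{L^2}^2+(E+C)\max\kappa^2\le CE\qquad\text{whenever }E\le1 .
\]
Given a small $\epsilon$, choose $t_1\notin\Sigma$ with $E(t_1)\le\epsilon$ and $L(t_1)-L_\infty\le\epsilon$. Up to the next time in $\Sigma$ we have $E\le C\epsilon$, so the arc is almost straight. A tangential contact can then occur only at a fixed positive distance from both ends. The cut would remove a length greater than $\epsilon$, which is impossible. So $\Sigma\subset(0,t_1)$ and $E\to0$.

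Let $P(t)$ and $P'(t)$ be the endpoints, and let $\omega\subset\pO$ be the connected set of limit points of $P(t)$. For each $P\in\omega$, the segment from $P$ to $P^*=P-L_\infty\nu(P)$ is a $C^1$--limit of the arcs, so it is orthogonal to $\pO$ at $P^*$. It suffices to show that $\omega$ is a point, since $C^1$--convergence implies smooth convergence.

We use a \L ojasiewicz inequality. Suppose that $P=P(t)\in\omega$. From $|x_s+\nu(P)|\le C\sqrt E$ we get
\[
(P^*-P')\cdot\nu(P)=L-L_\infty+O(E),\qquad|P^*-P'|\le L-L_\infty+C\sqrt E .
\]
Both $P^*$ and $P'$ lie on $\pO$, so $|(P^*-P')\cdot\nu(P)|\le C|P^*-P'|^2$. Hence $L-L_\infty\le CE$ for large $t$. Since $L'=-E$, this gives $\int_{t'}^{t''}\sqrt E\dt\le C\sqrt{L(t')-L_\infty}$ whenever $P(t)\in\omega$ on $[t',t'']$.

For smooth $\psi(x)$ we have $|\frac{\rm d}{{\rm d}t}\int\psi\ds|\le C\sqrt E$. So the change of $\int\psi\ds$ over such intervals tends to zero as $t'\to\infty$. If $\omega$ were not a point, then $P(t)$ would travel infinitely often within $\omega$ between two fixed points whose segments are different. Choosing a $\psi$ with different integrals over these segments gives a contradiction.
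\end{proof}

We can now complete the proof of Theorem~\ref{thm:main}. Evolve each component of $\cG_0$ by its maximal classical flow, using Lemma~\ref{lem:restart} for the arcs. By \cite{GH,Gr}, a closed curve either shrinks to a point, or touches $\pO$ in finite time while it is still embedded and analytic. In the second case, our assumption on $\pO$ shows that it coincides with a component of $\pO$, or has finitely many contacts, all of finite order. For arcs we have Lemma~\ref{lem:limit}. So whenever a classical flow ends, cutting its limit produces finitely many admissible arcs, each with a tangential end. We restart these by Lemma~\ref{lem:restart} and repeat.

The classical flows obtained in this way form finitely many trees, in which every vertex has finitely many children. If one of the trees were infinite, K\"onig's lemma would provide an infinite path. After a shift of time, this is a branch with an infinite set $\Sigma$, contradicting Lemma~\ref{lem:finite} or Lemma~\ref{lem:infty}. So there are only finitely many classical flows altogether.

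Arcs that are cut from the same curve separate at once by Lemma~\ref{lem:restart}(c), and they remain disjoint by Remark~\ref{rem:avoid}. We have therefore constructed a flow with cuts that satisfies (ii), and (iii) follows from Lemma~\ref{lem:infty}. Any other flow with cuts agrees with it by induction over the times $T_i$ of both flows. Here we use the uniqueness in Lemma~\ref{lem:restart} for arcs, and the comparison principle for closed curves. This proves (i). \qed

\section{Level set flow}\label{sec:ls}

For $\varphi_0\in C^\infty(\cO)$, let $\varphi\in C(\cO\times[0,\infty))$ be the viscosity solution of
\[
\varphi_t=|\nabla\varphi|\operatorname{div}\frac{\nabla\varphi}{|\nabla\varphi|}\ \text{ in }\Omega,\qquad\partial_\nu\varphi=0\ \text{ on }\pO,\qquad\varphi(\cdot,0)=\varphi_0 .
\]
Existence and the comparison principle are due to Giga and Sato \cite{GS}. The induced evolution of closed sets is a semigroup, preserves inclusions and agrees with classical flows; see \cite[Section~3]{EHIZ}. It describes the sharp interface limit of the Allen--Cahn equation with Neumann boundary conditions \cite{KKR,BD}. The following result shows that almost every such front behaves as described in \cite{RSK} after finitely many cuts.

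\begin{corollary}
Let $\Omega$ be as in Theorem~\ref{thm:main}. For almost every $\lambda$, the set $\{\varphi=\lambda\}$ is the closure in space-time of the flow with cuts that starts from $\{\varphi_0=\lambda\}$. In particular, it has finitely many singular times, and it vanishes or converges to finitely many orthogonal chords.
\end{corollary}
\begin{proof}
Let $\lambda$ be a regular value of $\varphi_0$ and of $\varphi_0|_{\pO}$, so that Theorem~\ref{thm:main} applies. We also require that $\lambda$ is not one of the countably many local extreme values of $\varphi$. Let $\mathcal K$ be the closure of the flow with cuts. By the properties just recalled, $\max|\varphi-\lambda|$ is nonincreasing along each classical flow. Hence $\mathcal K\subset\{\varphi=\lambda\}$.

Apart from finitely many extinction points, $\mathcal K\cap(\Omega\times[0,\infty))$ is a smooth properly embedded surface with boundary in $\{t=0\}$. Any path from $\{\varphi_0>\lambda\}\times\{0\}$ to $\{\varphi_0<\lambda\}\times\{0\}$ is homotopic to a path in $\{t=0\}$. Counting intersections modulo two, we see that it meets $\mathcal K$.

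By the comparison principle, every component of $\{\varphi>\lambda\}$ and of $\{\varphi<\lambda\}$ reaches $\{t=0\}$. By the choice of $\lambda$, every neighbourhood of a point of $\{\varphi=\lambda\}$ meets both sets. If such a point were not in $\mathcal K$, we would obtain a path as above that avoids $\mathcal K$.
\end{proof}

\appendix
\section{Appendix}

Here we prove Lemma~\ref{lem:restart}. The proof uses Lemmas~\ref{lem:dist} and \ref{lem:hole}, but nothing from Section~\ref{sec:proof}.

\emph{Coordinates.} Near an endpoint of $\Gamma$ let $X$ be the arclength coordinate of the nearest point on $\pO$. The Euclidean metric is ${\rm d}h^2+(1-k(X)h)^2{\rm d}X^2$, where $k$ is the curvature of $\pO$. Since the order of contact is finite, $\Gamma$ is locally a graph $X=X_0(h)$, with $X_0$ continuous for $h\ge0$ and smooth for $h>0$.

Choose a smooth vector field $Y$ that equals $\pm\partial_X$ near each endpoint and is transversal to the interior of $\Gamma$. Let $\Psi_\lambda$ be its flow. For small $\lambda_0$, the set $U=\{\Psi_\lambda(z):z\in\Gamma,\ |\lambda|<\lambda_0\}$ is a neighbourhood of $\Gamma$ in $\cO$. If the two endpoints coincide, then $U$ is only immersed. In that case we regard all curves as lying in $U$, so that the two ends are treated separately. This is legitimate because the proofs of Lemmas~\ref{lem:dist} and \ref{lem:hole} are local.

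Let $\beta$ be the angle from $Y$ to $x_s$. We orient $Y$ so that $0<\beta<\pi$ in the interior of $\Gamma$. Near the ends we have $\sin\beta=|h_s|$. At a tangential end of order $m$ we let $\Gamma$ lie in $\{\xi\ge0\}$, so that $h$ is comparable to $\xi^m$ and $\sin\beta$ to $\xi^{m-1}$. We describe the case $\beta\to0$; the case $\beta\to\pi$ is symmetric.

\emph{Approximation.} Define $\Gamma^\eta$ by multiplying $X_0'$ with a cutoff function that vanishes for $h\le\eta/2$ and equals $1$ for $h\ge\eta$, leaving $X_0$ unchanged for $h\ge\eta$. These arcs are orthogonal to $\pO$, and they converge to $\Gamma$ together with their lengths. Near a tangential end they satisfy $\xi>0$, $h\le C\xi^m$ and $\beta\ge c\xi^{m-1}$, uniformly in $\eta$.

Using a partition of unity, we find smooth functions $\beta_-\le\frac\pi2\le\beta_+$ on $U$ with $\beta_+-\beta_-\le2$ and the following properties. On $\Gamma^\eta$ we have $\beta_-\le\beta\le\beta_+$ for all small $\eta$. On $\Gamma$ we have $0<\beta_-$ and $\beta_+<\pi$, except that $\beta_-=c_0\xi^{m-1}$ near a tangential end.

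Let $\Gamma^\eta(t)$ be the classical flow starting from $\Gamma^\eta$. We derive estimates for as long as it exists and $t\le t_1$, where $t_1$ is small and independent of $\eta$. By Lemma~\ref{lem:dist}, it stays within $C\sqrt t$ of $\Gamma^\eta$, and hence in $U$. By \eqref{eq:H} we have $|\cH(\beta-\beta_\pm)|\le C$, and $\beta=\frac\pi2$ at the endpoints. Therefore
\begin{equation}\label{eq:beta}
\beta_--Ct\le\beta\le\beta_++Ct .
\end{equation}

Near a tangential end, the maximum principle gives $h\le C(|\xi|^m+t)$ on $\Gamma^\eta(t)\cap Q$. Given $t$, let $r=c_3t^{1/(m+1)}$ with $c_3$ small. We apply Lemma~\ref{lem:hole} on $[0,t]$ with $w=Cr^m$, $\xi_0=-2w$ and $a=r+2w$. Since the arc is connected and leaves $Q$ only through the side $\xi=\delta$, it follows that $\xi\ge r$ on $\Gamma^\eta(t)\cap Q$. In particular $t\ll\xi^{m-1}$ there, and so
\begin{equation}\label{eq:tip}
\xi\ge c\,t^{\frac1{m+1}},\qquad\sin\beta\ge c\,\xi^{m-1}\ge c\bigl(t^{\frac{m-1}{m+1}}+h\bigr)\qquad\text{on }\Gamma^\eta(t)\cap Q .
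\end{equation}
Away from the tangential ends, \eqref{eq:beta} gives $\sin\beta\ge c$.

Thus $\Gamma^\eta(t)$ crosses each trajectory of $Y$ in $U$ exactly once, and it meets $\pO$ only at its ends. Near the ends it is a graph over the $h$--axis, with a gradient bound for $t>0$ that is independent of $\eta$. By \eqref{eq:beta}, the oscillation of $\theta$ in balls of a fixed small radius is less than $\frac{2\pi}3$. This gives (b), and the interior estimates for graphs give
\begin{equation}\label{eq:kap}
|\kappa|\le C\bigl(h^{-1}+t^{-1/2}\bigr).
\end{equation}

Consequently the flows exist up to $t_1$, with uniform bounds on all derivatives on compact subintervals of $(0,t_1]$. Away from the ends these bounds hold up to $t=0$. A subsequence converges as $\eta\to0$ to a classical flow $\Gamma(t)$ that satisfies \eqref{eq:tip} and \eqref{eq:kap}. Property (c) is part of \eqref{eq:tip}. It also shows that $\Gamma(t)$ is embedded when the ends of $\Gamma$ coincide.

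The arc $\Gamma(t)$ is a graph over $\Gamma$ along $Y$, and it lies within $C\sqrt t$ of $\Gamma$. So it converges to $\Gamma$ as $t\searrow0$. Its length is at most that of $\Gamma$, and (a) follows by lower semicontinuity.

\emph{Uniqueness.} Define $\lambda(x,t)$ near $\Gamma$ by $x\in\Psi_{\lambda(x,t)}(\Gamma(t))$. This function is smooth for $t>0$. Let $\tilde\Gamma(t)$ be another classical flow that converges to $\Gamma$, and let $M(t)=\max_{\tilde\Gamma(t)}|\lambda|$. Then $M(t)\to0$ as $t\searrow0$.

At a point where the maximum is attained, say with $\lambda=M$, the curve $\tilde\Gamma(t)$ is tangent to $\Psi_M(\Gamma(t))$. This is also true at an endpoint, because $\Psi_M$ preserves orthogonality to $\pO$. So $\lambda_s=0$ and $\lambda_{ss}\le0$ along $\tilde\Gamma(t)$ at this point, and $M'\le\cH\lambda$ for almost every $t$. By \eqref{eq:H}, $|\cH\lambda|$ equals $|\nabla\lambda|$ times the modulus of the difference between the normal velocity and the curvature of the level curve $\Psi_M(\Gamma(t))$, with $M$ held fixed.

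The pullback of the Euclidean metric by $\Psi_M$ differs from that metric by $O(Mh)$, and its first derivatives differ by $O(M)$. So the difference in question is at most $CM(1+h|\kappa|)$, while $|\nabla\lambda|\le C/\sin\beta$. Here $h$, $\kappa$ and $\beta$ are evaluated on $\Gamma(t)$. If $m$ is the larger of the two orders of contact, then \eqref{eq:tip} and \eqref{eq:kap} give
\[
M'\le CM\,\sup_{\Gamma(t)}\frac{1+h\,t^{-1/2}}{\sin\beta}\le C\bigl(t^{-\frac{m-1}{m+1}}+t^{-\frac12}\bigr)M .
\]
The coefficient is integrable at $t=0$. Hence $M=0$ by Gronwall's lemma, and $\tilde\Gamma(t)=\Gamma(t)$ for small $t$. \qed

\end{document}
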